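\documentclass{article}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}

\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Strong recurrence of the frog model on the 3-ary tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Place an active particle at the root of the 3-ary tree and one sleeping particle at every other vertex. Active particles perform independent simple random walks and wake the sleeping particles that they find. We prove that this process, the frog model, almost surely visits the root infinitely often, as conjectured by Hoffman, Johnson and Junge. Recurrence was previously known for the binary tree and the 3,2-alternating tree. We also prove that the number of visits grows linearly in time, and that the probability that the root is occupied at an even time is bounded away from zero. This rules out the weak recurrence that simulations had suggested.
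\end{abstract}

\section{Introduction}

In the frog model on a rooted graph, the root initially holds an active frog and every other vertex holds one sleeping frog. Active frogs perform independent simple random walks in discrete time, and a sleeping frog becomes active when its vertex is first visited. The model is called recurrent if the root is almost surely visited infinitely often, and transient if it is almost surely visited finitely often.

Let $\T_d$ be the rooted tree in which every vertex has $d$ children. Hoffman, Johnson and Junge \cite{HJJ1} proved that the model is recurrent on $\T_2$ and transient on $\T_d$ for $d\geq5$. They conjectured recurrence on $\T_3$ and transience on $\T_4$ \cite[Conjecture 2]{HJJ1}. Their simulations also suggested that on $\T_3$ the model is only weakly recurrent, meaning that the probability that the root is occupied tends to zero \cite[Open Question 3]{HJJ1}. If this probability stays bounded away from zero at even times, the model is called strongly recurrent.

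The closest earlier result on the recurrent side is due to Rosenberg \cite{R}, who gave a computer-assisted proof of recurrence on the tree whose generations alternate between three and two children. On $\T_3$ itself, recurrence was known after adding frogs or adding drift. With a Poisson number of frogs per vertex, the model on $\T_d$ is recurrent when the mean exceeds a critical value of order $d$ \cite{HJJ2,JJ1}, and the number of visits to the root grows linearly when the mean is at least $5d^2$ \cite{HJJ3}. With one frog per vertex, let each step from a non-root vertex go to the parent with probability $p$ and otherwise to a uniformly chosen child. The infimum $p_d$ of the $p$ for which this model is recurrent was introduced in \cite{BFJJT}. The bound $p_3\leq5/17$ of \cite{BJL} was improved to $p_3\leq42/145$ in \cite{PM}, while simple random walk corresponds to $p=1/4$.

These recurrence proofs pass to a self-similar model, in which the loops of each walk are erased and only one frog (in \cite{R}, sometimes two) may enter a subtree. As Rosenberg observed, such reductions appear to destroy recurrence on $\T_3$. We keep part of the erased loops, and we allow any number of frogs to enter a subtree.

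\medskip
\noindent
{\bf Statement and discussion of main results.} Our first theorem is the recurrence half of the conjecture.

\begin{theorem}\label{thm:rec}
The frog model on $\T_3$ is recurrent.
\end{theorem}

The second shows that the recurrence is strong, so that Open Question 3 of \cite{HJJ1} has a negative answer.

\begin{theorem}\label{thm:strong}
There is a constant $c>0$ for which the frog model on $\T_3$ has the following properties.
\begin{enumerate}
\item[(i)] Almost surely, for all large $n$, every vertex within distance $cn$ of the root is visited by time $n$.
\item[(ii)] Almost surely, for all large $n$, there are at least $cn$ visits to the root by time $n$.
\item[(iii)] For every $n\geq0$, the root is occupied at time $2n$ with probability at least $c$.
\end{enumerate}
\end{theorem}

The linear orders in (i) and (ii) are optimal: only $n$ levels can be reached by time $n$, and the frogs of each level make a bounded expected number of visits to the root. Theorem \ref{thm:rec} also determines the critical drift. If $p<1/4$, the expected number of frogs that reach the root is at most $\sum_n(3p/(1-p))^n<\infty$, and each visits it finitely often. We therefore have the following.

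\begin{cor}
$p_3=1/4$.
\end{cor}

We do not settle the other half of the conjecture. The tree $\T_4$ is now the only $d$-ary tree on which recurrence is undecided.

The proof of Theorem \ref{thm:rec} follows the bootstrapping scheme of \cite{HJJ1,R}, in which a bound on a generating function for the subtrees below a vertex is turned into a better bound for the subtree at that vertex. The new ingredient is the form of the bound. We compare a subtree with a box that releases a Poisson number of frogs when it opens. Some boxes open at any visit, even one made during an erased loop. The others are locked, and every frog that enters has its own chance of opening them. The induction step then reduces to an inequality for three boxes, which can be checked by hand. Theorem \ref{thm:strong} is deduced from this by a second induction, over time, based on H\"older's inequality.

\section{Recurrence for $\T_3$}

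2.1. {\bf The non-backtracking model with touches.} Write $\varnothing$ for the root, $|v|$ for the level of $v$, and $\T_3(v)$ for the subtree formed by $v$ and its descendants. Regard $\T_3$ as a subtree of the 4-regular tree $\T$, and call the fourth neighbor of $\varnothing$ its parent. Simple random walk on $\T$ hits a given neighbor of its starting point with probability $1/3$.

For such a walk started at $\xi_0$, let $\xi_{k+1}$ be its position just after its last visit to $\xi_k$. The non-backtracking path $\xi_0,\xi_1,\dots$ is the \emph{ray} of the walk. Cutting the walk just after each of these last visits divides it into \emph{stages}, with stage $k$ running from $\xi_k$ to $\xi_{k+1}$. For $k\geq1$, given the stages before stage $k$, the rest of the walk is a simple random walk from $\xi_k$ conditioned never to hit $\xi_{k-1}$. We say that stage $k$ \emph{touches} the neighbors of $\xi_k$ that it visits.

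\begin{lemma}\label{lem:touch}
Condition on the stages before stage $k$. Let $\Sigma$ be a set of $s$ neighbors of $\xi_k$ and let $\zeta\notin\Sigma$ be another neighbor, with $\xi_{k-1}\notin\Sigma\cup\{\zeta\}$ if $k\geq1$. The probability that $\xi_{k+1}=\zeta$ and stage $k$ touches no vertex of $\Sigma$ is $\frac{2}{8+s}$ if $k=0$, and $\frac{3}{9+s}$ if $k\geq1$.
\end{lemma}

\begin{proof}
A departure from $\xi_0$ goes into $\Sigma$ with probability $s/4$. For each of the other $4-s$ neighbors, it goes to that neighbor and never comes back with probability $\frac14\cdot\frac23=\frac16$. Otherwise the walk returns to $\xi_0$ without having touched $\Sigma$. For $k=0$ the probability is therefore
$$\frac{1/6}{s/4+(4-s)/6}=\frac{2}{8+s}.$$
For $k\geq1$, apply this to $\Sigma\cup\{\xi_{k-1}\}$ and divide by $2/3$.
\end{proof}

In the \emph{touch model}, every frog has an independent walk on $\T$, and once awake it moves along its ray at one step per unit of time. Its step from $\xi_k$ wakes the frog at $\xi_{k+1}$. If $k=0$, or if $\xi_{k-1}$ is the parent of $\xi_k$, this step also wakes the frogs at all children of $\xi_k$ touched in stage $k$. Touches by a frog that has just arrived from a child are ignored from now on. A frog \emph{enters} $v$ when it steps to $v$ from the parent of $v$, and \emph{exits} $v$ when it takes the opposite step.

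\begin{defn}
For $j\geq0$, let $\M_j(v)$ be the touch model on $\T_3(v)$ in which the frogs awake at time $0$ are the frog born at $v$ and $j$ additional frogs that have just entered $v$. Let $V_j$ be the number of frogs that exit $v$.
\end{defn}

The law of this process does not depend on $v$, and we often write $\M_j$. Three properties will be used repeatedly. Adding active frogs can only make other frogs wake earlier. A frog that enters $v$ stays in $\T_3(v)$, and a frog that exits $v$ never returns to $\T_3(v)$. Finally, given its latest step, the future of a frog is independent of its past and of the other walks. In particular, a frog that enters $v$ generates, together with the frogs born in $\T_3(v)$, a copy of $\M_1(v)$.

\begin{prop}\label{prop:couple}
The number of visits to the root in the frog model on $\T_3$ stochastically dominates $V_1$.
\end{prop}

\begin{proof}
We use the coupling of \cite{HJJ1}. Give each sleeping frog a simple random walk on $\T$. Delete its excursions from $\varnothing$ out of $\T_3$, and if it leaves $\T_3$ for good, continue it from $\varnothing$ by an independent walk on $\T_3$. The result is a simple random walk on $\T_3$. Give the initial frog a simple random walk on $\T_3$. Just after its last visit to $\varnothing$ it is at a child $v$ of the root, and from there it is a simple random walk conditioned to stay in $\T_3(v)$. It therefore generates a copy of $\M_1(v)$. Every frog woken in this copy is woken in the original model, and every frog that exits $v$ visits the root.
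\end{proof}

\medskip
\noindent
2.2. {\bf Replacing subtrees by boxes.} Mark each exit from $v$ in $\M_j(v)$ independently with probability $t\in[0,1]$. We call the occurrence of a marked exit a \emph{success}, and write $f_j(t)$ for the probability of failure. Thus $f_j(t)=\E[(1-t)^{V_j}]$ for $t>0$, and $f_j(0)=1$.

\begin{defn}
Let $\epsilon_j=\frac25\cdot3^{-j}$. For $\lambda\geq0$, let $\B(\lambda)$ be the statement that
$$f_j(t)\leq\epsilon_j+(1-\epsilon_j)e^{-\lambda t}\qquad\text{for all }j\geq0\text{ and }t\in[0,1].$$
\end{defn}

The statement $\B(0)$ is trivial. The main step is the following, which is proved in Section 2.5.

\begin{theorem}\label{thm:step}
For every $\lambda\geq0$, $\B(\lambda)$ implies $\B(\lambda+0.003)$.
\end{theorem}

Let $v_1,v_2,v_3$ be the children of $v$. A \emph{box} at $v_i$ replaces $\T_3(v_i)$ and its frogs, and absorbs all frogs that enter $v_i$. It is \emph{unlocked} with probability $3/5$ and \emph{locked} with probability $2/5$. An unlocked box opens when $v_i$ is touched or entered. A locked box opens when $v_i$ is entered by a frog that has a key, and each entering frog has a key with probability $2/3$. A box opens at most once, and it then releases a Poisson number of frogs with mean $\lambda$. These step from $v_i$ to $v$ and continue as in the touch model. All of these choices are independent.

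If $v_i$ is touched or entered, and exactly $k$ frogs enter it, then the box stays closed with probability $\epsilon_k$. Let $F_j(t)$ be the probability of failure in $\M_j(v)$ when all three subtrees are replaced by boxes. The proof of the next lemma makes one replacement at a time, in the spirit of the comparison theorem of Johnson and Junge \cite{JJ2}.

\begin{lemma}\label{lem:replace}
If $\B(\lambda)$ holds, then $f_j(t)\leq F_j(t)$ for all $j$ and $t$.
\end{lemma}

\begin{proof}
Suppose that each of $v_2,v_3$ carries either a subtree or a box. By symmetry, it suffices to show that replacing the subtree at $v_1$ by a box does not decrease the probability of failure.

Let $\mathcal F$ record the types and contents of any boxes at $v_2,v_3$, and the steps, touches, keys and marks of all frogs that do not originate in the branch at $v_1$. For a frog that enters $v_1$, we record neither its key nor its later behavior. Consider the \emph{silent} process, in which $v_1$ absorbs frogs and emits none. It is determined by $\mathcal F$. If it succeeds, or if $v_1$ is neither touched nor entered in it, then the outcome does not depend on what is placed at $v_1$. Assume otherwise, and let $k\in\{0,1,\dots,\infty\}$ be the number of frogs that enter $v_1$ in the silent process.

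Call a frog emitted from $v_1$ \emph{good} if adding it to the silent process produces a success. Given $\mathcal F$, this depends only on what the frog does after exiting $v_1$. Hence emitted frogs are good independently, with an $\mathcal F$-measurable probability $t'$. Every waking of a frog and every opening of a box is caused by a single frog. Consequently, adding a collection of emitted frogs to the silent process produces a success if and only if one of them is good.

A box at $v_1$ emits nothing until it opens, so it opens if and only if the frogs of the silent process open it. With a box, the conditional probability of failure is therefore exactly
$$\epsilon_k+(1-\epsilon_k)e^{-\lambda t'},\qquad\text{where }\epsilon_\infty=0.$$
With a subtree, the frog at $v_1$ is woken, and together with the $k$ entering frogs it generates a process whose conditional law is that of $\M_k(v_1)$. All exits of this process are emitted. The conditional probability of failure is thus at most $f_k(t')$, or at most $\inf_i f_i(t')$ if $k=\infty$. Now apply $\B(\lambda)$.
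\end{proof}

\medskip
\noindent
2.3. {\bf The system of three boxes.} Let $S$ be a set consisting of $s$ unlocked and $l$ locked boxes. By Lemma \ref{lem:touch}, a frog that has just entered $v$ would open no box of $S$ with probability
$$A=\frac{3}{9+s}\Big(3-s-l+\frac l3\Big)=\frac{9-3s-2l}{9+s}.$$
Similarly, the frog born at $v$ would neither open a box of $S$ nor make a marked exit with probability
$$B(t)=\frac{2}{8+s}\Big(3-s-l+\frac l3+1-t\Big)=\frac{2(12-3s-2l-3t)}{3(8+s)}.$$
If $S$ is nonempty, then $B(t)\leq(1-0.3t)B(0)$. The values we need are
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cc|ccc|cccc}
(s,l)&(1,0)&(0,1)&(2,0)&(1,1)&(0,2)&(3,0)&(2,1)&(1,2)&(0,3)\\ \hline
A&\frac35&\frac79&\frac3{11}&\frac25&\frac59&0&\frac1{11}&\frac15&\frac13\\
B(0)&\frac23&\frac56&\frac25&\frac{14}{27}&\frac23&\frac2{11}&\frac4{15}&\frac{10}{27}&\frac12
\end{array}$$

Fix $j$ and put $g(S)=A^jB(0)$, with $0^0=1$. This is the probability that none of the $j+1$ initial frogs would open a box of $S$, so it decreases as $S$ grows. Let $\bar g=\E[g(\{1,2,3\})]$, where the expectation is over the types of the boxes, and let
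$$\Delta_{sl}=g(S)-\E\big[g(\{1,2,3\})\mid\text{the types of the boxes in }S\big]\geq0.$$
Finally, define
$$a_1=\tfrac35\Delta_{10},\qquad a_2=\tfrac25\Delta_{01},\qquad a_3=\tfrac9{25}\Delta_{20},\qquad a_4=\tfrac{12}{25}\Delta_{11},\qquad a_5=\tfrac4{25}\Delta_{02}.$$

\begin{lemma}\label{lem:three}
Suppose that the positive constants $K,L,\gamma$ satisfy $L\geq a_3+a_4+a_5$, $\gamma\leq\epsilon_j-\bar g$, and
$$K\geq\max\{a_2+1.206a_3+1.605a_4+2a_5,\ \ a_1+a_2+0.314a_3+0.167a_4\}.$$
For $\lambda\geq0$ and $0<t\leq1$, put $r=e^{-4\lambda/9}$, $w=e^{\lambda t/3}-1$, $Q=1+w+w^2/3$, and
$$\Psi=\frac{3w}{t}\Big((1-0.3t)(K+Lw)r-\gamma Q\Big).$$
Then
$$F_j(t)\leq\epsilon_j+(1-\epsilon_j)e^{-\lambda t}-\Big(\frac14-\Psi\Big)te^{-\lambda t}.$$
\end{lemma}

\begin{proof}
Sample in advance the frogs in each box, with their destinations, keys and marks. Let $D$ be the set of boxes whose opening would lead to a success. That is, $D$ is the smallest set that contains every box holding a frog that would make a marked exit or open a box of $D$. Failure occurs exactly when no initial frog opens a box of $D$ and the frog born at $v$ does not make a marked exit. The initial frogs are independent of $D$ and of the types.

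Put $p=e^{-\lambda t/3}=1/(1+w)$ and $x=e^{-\lambda/9}$. A box holds no frog that would make a marked exit with probability $p$. It holds no frog that would open another given box $i$ with probability $q_i$, where $q_i=x^3$ if box $i$ is unlocked and $q_i=x^2$ if it is locked. Given the types, all these events are independent by Poisson thinning. Hence, given the types,
\begin{align*}
\PP(D=\emptyset)&=p^3,\\
\PP(D=\{1\})&=(1-p)(pq_1)^2=p^3wq_1^2,\\
\PP(D=\{1,2\})&=\big((1-p)^2+(1-p)p(2-q_1-q_2)\big)pq_1q_2=p^3w(w+2-q_1-q_2)q_1q_2.
\end{align*}
None of these expressions involves the types of the boxes outside $D$. Write $g(D)$ as $g(\{1,2,3\})+\big(g(D)-g(\{1,2,3\})\big)$, and note that $1-p^3=3p^3wQ$. Summing over the three singletons and the three pairs and averaging over the types gives
$$\E[g(D);D\neq\emptyset]=3p^3w\,(\bar gQ+U+wW),$$
where
\begin{align*}
U&=x^4\big(a_1x^2+a_2+2a_3(x^2-x^5)+a_4(2x-x^3-x^4)+2a_5(1-x^2)\big),\\
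W&=a_3x^6+a_4x^5+a_5x^4.
\end{align*}
Since $x^4=r$, we have $W\leq Lr$. The expressions $x^2-x^5$ and $2x-x^3-x^4$ are concave functions of $x^2$. Their tangent lines at $x^2=25/36$, rounded upwards, give
$$x^2-x^5\leq0.603(1-x^2)+0.157x^2,\qquad 2x-x^3-x^4\leq1.605(1-x^2)+0.167x^2$$
on $[0,1]$. It follows that $U\leq Kr$. Therefore
\begin{align*}
F_j(t)&\leq p^3\Big(1-\frac t4\Big)+(1-0.3t)\,\E[g(D);D\neq\emptyset]\\
&\leq p^3\Big(1-\frac t4+3w(1-0.3t)(K+Lw)r+3w\bar gQ\Big).
\end{align*}
Subtracting $\epsilon_j+(1-\epsilon_j)p^3=p^3(1+3w\epsilon_jQ)$ proves the lemma.
\end{proof}

\medskip
\noindent
2.4. {\bf Bounding $\Psi$.} The term $1/4$ in Lemma \ref{lem:three} is the gain from the frog born at $v$. We now show that it always exceeds the loss $\Psi$.

\begin{prop}\label{prop:psi}
For every $j\geq0$, the constants in Lemma \ref{lem:three} can be chosen so that $\Psi\leq0.247$ for all $\lambda\geq0$ and $0<t\leq1$.
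\end{prop}

\begin{proof}
The values of $A$ and $B(0)$ give the following upper bounds for $a_1,\dots,a_5$ and $\bar g$, and hence the admissible choices of $K,L,\gamma$ shown. In the row $j=3$, each $\Delta_{sl}$ has been replaced by the larger number $A^3B(0)$.
$$\renewcommand{\arraystretch}{1.15}
\begin{array}{c|ccccc|c|ccc}
j&a_1&a_2&a_3&a_4&a_5&\bar g&K&L&\gamma\\ \hline
0&.2484&.1919&.0664&.1010&.0392&.2932&.513&.207&.106\\
1&.2260&.2309&.0358&.0784&.0415&.0425&.483&.156&.090\\
2&.1420&.1950&.0104&.0364&.0280&.0088&.347&.075&.035\\
3&.0864&.1569&.0030&.0160&.0183&.0022&.247&.038&.012
\end{array}$$
If $\lambda=0$ then $\Psi=0$, so assume $\lambda>0$.

\medskip
\noindent
(i) $j\leq2$.

\medskip
\noindent
Write
$$\Psi=\frac{3w}t\big((K+Lw)r-\gamma Q\big)-0.9w(K+Lw)r.$$
We may assume that $(K+Lw)r-\gamma Q>0$, since otherwise $\Psi\leq0$. We have
$$\frac{3w}t=\frac{\lambda w}{\log(1+w)}\leq\lambda\Big(1+\frac w2\Big),\qquad \lambda r\leq\frac9{4e}<0.9,\qquad\Big(1+\frac w2\Big)Q\geq1+\frac32w+\frac56w^2.$$
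These inequalities give
\begin{equation}\label{eq:poly}
\Psi\leq\lambda(Kr-\gamma)+\lambda w\Big[\Big(\frac K2+L\Big)r-Kr^2-\frac32\gamma\Big]+\lambda w^2\Big[L\Big(\frac r2-r^2\Big)-\frac56\gamma\Big].
\end{equation}
Maximizing over $r$ shows that the first bracket is nonpositive if $(K/2+L)^2\leq6K\gamma$. For $j=0,1,2$ the left side is less than $0.22,\ 0.16,\ 0.062$, while the right side is greater than $0.32,\ 0.26,\ 0.072$. The second bracket is nonpositive because $L/16\leq5\gamma/6$ in each case.

It remains to bound the first term of \eqref{eq:poly}. Put $z=4\lambda/9$. For $z_0\in(0,1)$ and all $z\geq0$,
$$ze^{-z}\leq z_0^2e^{-z_0}+(1-z_0)e^{-z_0}z.$$
Indeed, the right side is an increasing tangent line, and $ze^{-z}$ is concave on $[0,1]$ and decreasing afterwards. Hence
$$\lambda(Kr-\gamma)\leq\tfrac94Kz_0^2e^{-z_0}\qquad\text{provided that}\qquad K(1-z_0)e^{-z_0}\leq\gamma.$$
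For $j=0,1,2$ take $z_0=0.62,\ 0.65,\ 0.8$. Then $K(1-z_0)e^{-z_0}$ is less than $0.105,\ 0.089,\ 0.032$, so the condition holds. The resulting bounds on $\Psi$ are less than $0.239,\ 0.240,\ 0.225$.

\medskip
\noindent
(ii) $j\geq3$.

\medskip
\noindent
For sets of one, two and three boxes, $A$ is at most $7/9$, $5/9$ and $1/3$ respectively. By the last row of the table, we may therefore take
$$K=0.247\,(7/9)^{j-3},\qquad L=0.038\,(5/9)^{j-3},\qquad\gamma=0.012\,(1/3)^{j-3}.$$
We claim that $K+Lw-\gamma(1+w)^2\leq0.247$. For $j=3$ this follows from $(1+w)^2\geq4w$ and $L\leq4\gamma$. For $j\geq4$ the left side is at most
$$K+\frac{L^2}{4\gamma}\leq0.193+0.031\,(25/27)^{j-3}<0.247.$$
Since $(1+w)r\leq1$, we have $Q\geq1+w\geq(1-0.3t)(1+w)^2r$. The claim now yields
\begin{equation}\label{eq:large}
\Psi\leq0.247\,(1-0.3t)\,\frac{3wr}t.
\end{equation}
Put $\theta=3t/4$, so that $wr=r^{1-\theta}-r$. Maximizing over $r$ gives
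$$\frac{3wr}{t}\leq\frac94(1-\theta)^{(1-\theta)/\theta}=\frac94\exp\Big(-1+\sum_{n\geq1}\frac{\theta^n}{n(n+1)}\Big).$$
The exponential is a convex function of $t$, with values $e^{-1}<0.368$ at $t=0$ and $4^{-1/3}<0.63$ at $t=1$. It is thus at most $0.368+0.262t$. Finally,
$$(1-0.3t)(0.368+0.262t)=0.368+0.1516t-0.0786t^2\leq0.442<\tfrac49,$$
and so \eqref{eq:large} gives $\Psi\leq0.247$.
\end{proof}

\medskip
\noindent
2.5. {\bf Completing the proof of Theorem \ref{thm:rec}.}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Assume $\B(\lambda)$ and let $\delta=0.003$. The case $t=0$ is trivial. For $t>0$, Lemmas \ref{lem:replace} and \ref{lem:three} and Proposition \ref{prop:psi} give
\begin{align*}
f_j(t)&\leq\epsilon_j+(1-\epsilon_j)e^{-\lambda t}-\delta te^{-\lambda t}\\
&\leq\epsilon_j+(1-\epsilon_j)(1-\delta t)e^{-\lambda t}\leq\epsilon_j+(1-\epsilon_j)e^{-(\lambda+\delta)t}.\qedhere
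\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
By induction, $\B(\lambda)$ holds for arbitrarily large $\lambda$. Hence $f_1(t)\leq\epsilon_1=2/15$ for every $t\in(0,1]$. Letting $t\downarrow0$ shows that $q=\PP(V_1<\infty)$ is at most $2/15$.

In $\M_1(v)$ the additional frog enters a child of $v$, where it generates a copy of $\M_1$. With probability $1/2$ the frog born at $v$ enters a different child, where it generates an independent copy. Each exit from either copy goes on to exit $v$ independently with probability $1/3$. So if one of the copies has infinitely many exits, then $V_1=\infty$ almost surely. Thus $q\leq\frac12q+\frac12q^2$, and since $q<1$ we get $q=0$. Proposition \ref{prop:couple} finishes the proof.
\end{proof}

\section{Strong recurrence for $\T_3$}

3.1. {\bf The time of the first marked exit.} For $k\geq1$, let $\tau_k$ be the time of the first marked exit in $\M_1$ when $t=3^{-k}$. We have shown that $V_1=\infty$ almost surely, so every $\tau_k$ is almost surely finite. This is enough to obtain an exponential moment.

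\begin{prop}\label{prop:exp}
There is an $\eta>0$ such that $\E[e^{\eta\tau_1}]<\infty$.
\end{prop}

\begin{proof}
We begin with a recursive inequality. In $\M_1(v)$, label the children so that the additional frog enters $v_1$, where it generates a copy of $\M_1$ at time $1$. For $i=2,3$, let $\sigma_i$ be the time, on the clock of this copy, of its first exit that goes on to enter $v_i$. Each $\sigma_i$ is distributed as $\tau_1$. The corresponding frog generates a copy of $\M_1$ at $v_i$ no later than time $2+\sigma_i$. For $i=1,2,3$, let $\tau^{(i)}$ be the time, on the clock of the copy at $v_i$, of its first exit that goes on to make a marked exit from $v$. Each $\tau^{(i)}$ is distributed as $\tau_{k+1}$. With $\sigma=\max(\sigma_2,\sigma_3)$, we have
\begin{equation}\label{eq:rec}
\tau_k\leq3+\min\big(\tau^{(1)},\ \sigma+\tau^{(2)},\ \sigma+\tau^{(3)}\big).
\end{equation}
The pair $(\tau^{(1)},\sigma)$, the variables $\tau^{(2)}$ and $\tau^{(3)}$, and the behavior of the frog born at $v$ are independent. That frog makes a marked exit at time $1$ with probability $3^{-k}/4$.

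Let $u_k=10/(3^k+6)$. Then $u_2=2/3$, and for $k\geq2$,
\begin{equation}\label{eq:u}
u_k\leq10\cdot3^{-k},\qquad2u_{k+1}<1,\qquad u_k\leq3u_{k+1}-2u_{k+1}^2.
\end{equation}
(After clearing denominators, the last inequality reads $16\cdot3^k\geq48$.) Let $\rho$ be $3$ plus the minimum of two independent copies of $\tau_2$. Since $\rho$ is almost surely finite, dominated convergence lets us fix $0<\eta\leq1/200$ such that
\begin{equation}\label{eq:eta}
\int_0^\infty e^s\min\big\{\PP(\eta\rho>s),\ 2e^{-4s/3}\big\}\,ds\leq0.001.
\end{equation}
We prove by induction on $n\geq0$ that
\begin{equation}\label{eq:tail}
\PP(\tau_k>n)\leq e^{-\eta u_kn}\qquad\text{for all }k\geq2.
\end{equation}
This is trivial for $n=0$. For $n=1,2$ it follows from $\PP(\tau_k>1)\leq1-3^{-k}/4$. Suppose that it holds for all $n\leq N$, where $N\geq2$, and put
$$\alpha=\E[e^{\eta(\rho\wedge N)}],\qquad\beta=\E[e^{\eta(\tau_1\wedge N)}].$$
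For $0\leq s<\eta N$, the case $k=2$ of \eqref{eq:tail} gives $\PP(\eta\rho>s)\leq e^{-\frac43(s-4\eta)}\leq2e^{-4s/3}$. Hence $\alpha\leq1.001$ by \eqref{eq:eta}.

Next we bound $\beta$. Since $e^{\max(a,b)}\leq e^a+e^b-1$ for $a,b\geq0$, we have $\E[e^{\eta(\sigma\wedge N)}]\leq2\beta-1$. Take $k=1$ and condition on the frog born at $v$. With probability $1/12$ it makes a marked exit. With probability $1/2$ it enters $v_2$ or $v_3$, and then two independent copies of $\M_1$ start at time $1$. In both cases $\tau_1$ is stochastically at most $\rho$. In the remaining case, \eqref{eq:rec} bounds $\tau_1$ by $\sigma$ plus an independent copy of $\rho$. Thus
$$\beta\leq\tfrac7{12}\alpha+\tfrac5{12}\alpha(2\beta-1).$$
As $\beta$ is finite, it follows that
\begin{equation}\label{eq:beta}
\beta\leq\frac{\alpha}{6-5\alpha}\leq1.007,\qquad\E[e^{\eta(\sigma\wedge N)}]\leq e^{0.015}.
\end{equation}

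Now let $k\geq2$, $u=u_{k+1}$ and $m=N-2$. By \eqref{eq:rec}, the induction hypothesis and H\"older's inequality,
\begin{align*}
\PP(\tau_k>N+1)&\leq\Big(1-\frac{3^{-k}}4\Big)\,\E\big[\mathbf 1_{\{\tau^{(1)}>m\}}\,e^{-2\eta u(m-\sigma\wedge m)}\big]\\
&\leq\Big(1-\frac{3^{-k}}4\Big)\,e^{-2\eta um}\,\PP(\tau^{(1)}>m)^{1-2u}\,\E[e^{\eta(\sigma\wedge N)}]^{2u}\\
&\leq\exp\Big(-\frac{3^{-k}}4-\eta m(3u-2u^2)+0.03u\Big).
\end{align*}
By \eqref{eq:u} we have $0.03u\leq0.1\cdot3^{-k}$ and $3\eta u_k\leq0.15\cdot3^{-k}$, so the last expression is at most $e^{-\eta u_k(m+3)}$. This completes the induction. Hence \eqref{eq:beta} holds for every $N\geq2$, and letting $N\to\infty$ proves the proposition.
\end{proof}

\medskip
\noindent
3.2. {\bf Passage times in the original model.} We return to the frog model on $\T_3$, with walks constructed as in Proposition \ref{prop:couple}. Let $T(v,y)$ be the time of the first visit to $y$ when these walks are used but only the frog born at $v$ is initially awake. Write $T(y)=T(\varnothing,y)$, so that $T(y)\leq T(v)+T(v,y)$. For $v\neq\varnothing$, let $E_v$ be the event that the ray of the frog born at $v$ begins with a step to a child of $v$. These events are independent and have probability $3/4$. Let $E_\varnothing$ be the sure event. The change of clock in the next proof is similar to one used in \cite{HJJ3}.

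\begin{lemma}\label{lem:passage}
There is a constant $C$ such that, for every $m\geq1$, every vertex $v$, and every $y\in\T_3(v)$ with $|y|-|v|\leq m$,
$$\PP\big(E_v\cap\{T(v,y)>Cm\}\big)\leq4^{-m}.$$
\end{lemma}

\begin{proof}
Let $v=y_0,y_1,\dots,y_\ell=y$ be the path from $v$ to $y$. Condition on $E_v$, and work first in the touch model. Designate the frog born at $v$. (If $v=\varnothing$, its first stage is its walk on $\T_3$ until just after its last visit to the root.) Suppose that the designated frog is at $y_i$ and is about to enter a child. If it enters $y_{i+1}$, it stays designated. Otherwise it generates a copy of $\M_1$ at a sibling of $y_{i+1}$, and we designate the first frog that exits this copy and enters $y_{i+1}$. The copies used lie in disjoint subtrees, and the future of an entering frog is independent of its past. So the time $R$ that this procedure takes to reach $y$ is stochastically at most a sum of $m$ independent copies of $2+\tau_1$.

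There is therefore a chain of distinct frogs leading from $v$ to $y$, each woken by the previous one, which uses at most $R$ stages in total. We may choose it as a function of the rays and touches. Given the rays and touches of all frogs, the durations of the stages are independent. They have uniformly exponential tails, because return probabilities on $\T$ and $\T_3$ decay exponentially, and because each stage is conditioned on one of finitely many outcomes, up to symmetry, all of positive probability. Hence there is a $\kappa>0$ such that every duration $J$ satisfies $\E[e^{\kappa J}\mid\text{rays and touches}]\leq e^\eta$, with $\eta$ as in Proposition \ref{prop:exp}.

Deleting excursions out of $\T_3$ only saves time, so $T(v,y)$ is at most the total duration of the stages in the chain. It follows that
$$\E[e^{\kappa T(v,y)}\mid E_v]\leq\E[e^{\eta R}\mid E_v]\leq\E[e^{\eta(2+\tau_1)}]^m.$$
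The lemma follows from Markov's inequality.
\end{proof}

\medskip
\noindent
3.3. {\bf Completing the proof of Theorem \ref{thm:strong}.} For $y\neq\varnothing$, let $H_y$ be the number of steps that the walk of the frog born at $y$ takes to hit the root. These variables are independent, and $\PP(H_y<\infty)=3^{-|y|}$. Conditioned on $H_y<\infty$, the walk steps towards the root with probability $3/4$ until it arrives. In that case $H_y$ is a sum of $|y|$ i.i.d.\ variables of mean $2$ and finite variance, whose support is the set of positive odd integers.

\begin{proof}[Proof of Theorem \ref{thm:strong}]
(i) By Lemma \ref{lem:passage}, some vertex of level $m$ is unvisited at time $Cm$ with probability at most $(3/4)^m$. The Borel--Cantelli lemma shows that almost surely, for all large $m$, all vertices of level at most $m$ are visited by time $Cm$.

\medskip
\noindent
(ii) By Markov's inequality, $\PP(H_y\leq4|y|)\geq\frac12\cdot3^{-|y|}$. The probabilities of these independent events, over $1\leq|y|\leq m$, add up to at least $m/2$. By the Chernoff bound and the Borel--Cantelli lemma, almost surely at least $m/4$ of them occur for all large $m$. By (i), each gives a visit to the root by time $(C+4)m$.

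\medskip
\noindent
(iii) The initial frog is at the root at any given even time with positive probability, so it suffices to treat large $n$. Let $m=\lceil\sqrt n\rceil$. Call an infinite descending path $\varnothing=y_0,y_1,\dots$ \emph{regular} if
$$T(y_{k+m})\leq T(y_k)+2Cm\qquad\text{for all }0\leq k\leq n.$$
Fix a path and a value of $k$. Except with probability at most $4^{-m}$, the event $E_{y_i}$ occurs for some $i$ with $\max(0,k-m)\leq i\leq k$. Except with probability at most $(m+1)4^{-2m}$, every such $i$ satisfies $T(y_i,y_{k+m})\leq2Cm$. Since $T(y_i)\leq T(y_k)$, a union bound over $k$ shows that a fixed path is regular with probability tending to $1$. So for large $n$, with probability at least $1/2$, the regular paths have measure at least $1/2$ under the uniform distribution on descending paths.

For $y\neq\varnothing$, let $\pi_y$ be the value of the function $h\mapsto\PP(H_y=h)$ at $h=2n-T(y)$. Along a regular path, $\varphi(k)=T(y_k)+2k$ is increasing, with $\varphi(0)=0$, $\varphi(k)\geq3k$, and $\varphi(k+m)-\varphi(k)\leq(2C+2)m$ for $k\leq n$. Let $k_0$ be the largest $k$ with $\varphi(k)\leq2n$. Then $n/(C+1)-m\leq k_0\leq2n/3$. For each of the $m$ values $k_0<k\leq k_0+m$, the number $2n-T(y_k)$ has the parity of $k$ and differs from $2k$ by at most $(2C+2)m=O(\sqrt k)$. By the local central limit theorem, $3^k\pi_{y_k}\geq c_1/\sqrt n$ for these $k$, where $c_1>0$ is a constant. Thus $\sum_k3^k\pi_{y_k}\geq c_1$ along every regular path. Averaging over paths gives
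\begin{equation}\label{eq:mass}
\PP\Big(\sum_y\pi_y\geq\frac{c_1}2\Big)\geq\frac12.
\end{equation}

Let $G$ be the event that $T(y)+H_y=2n$ for some $y\neq\varnothing$. On $G$ the root is occupied at time $2n$. Order the non-root vertices by the times of their first visits, breaking ties by a fixed rule, and let $G_y$ be the event that no vertex $y'$ preceding $y$ satisfies $T(y')+H_{y'}=2n$. Neither $T(y)$ nor $G_y$ depends on the walk of the frog born at $y$. Hence, by \eqref{eq:mass},
$$\PP(G)=\sum_y\E[\pi_y;G_y]\geq\E\Big[\sum_y\pi_y;\,G^c\Big]\geq\frac{c_1}2\Big(\frac12-\PP(G)\Big).$$
This gives $\PP(G)\geq c_1/(4+2c_1)$, and the proof is complete.
\end{proof}

\end{document}
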